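\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, hyperref, times}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\numberwithin{Thm}{section}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Clm}[Thm]{Claim}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Obs}[Thm]{Observation}

\newcommand{\A}{\mathcal A}
\newcommand{\AC}{\mathcal{AC}}
\newcommand{\Miss}{\mathcal M}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{A universal bound on the complexity of fibered links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in any closed orientable three-manifold, all but finitely many fibered links whose pages have Euler characteristic at most $-3$ have monodromy of translation distance at most $4$ in the arc-and-curve complex. Links are counted up to isotopy, and there are no exceptions unless the manifold is hyperbolic. The constant $4$ is optimal. Along the way we show that a fibered link of distance at least $5$ induces a strongly irreducible Heegaard splitting, and that this splitting determines the link.
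\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, orientable three-manifold. By a \emph{fibered link} $L\subset M$ we mean a link together with a fibration $M\setminus L\to S^1$ whose fibers close up to compact surfaces bounded by $L$. These surfaces are the \emph{pages}, and isotopies of fibered links carry pages to pages. We write $\Sigma$ for the page and $\phi:\Sigma\to\Sigma$ for the monodromy, which fixes $\partial\Sigma$ pointwise. As in \cite{Cengiz}, we always assume $\chi(\Sigma)\le -3$. For a knot, this says that the genus is at least two. The union of two pages is a Heegaard surface of genus $1-\chi(\Sigma)$, which is said to be \emph{induced} by $L$.

Fix a set $Z$ consisting of one point on each component of $\partial \Sigma$. An arc in $\Sigma$ is \emph{essential} if it does not cut off a disk, and a simple closed curve is \emph{essential} if it is neither trivial nor peripheral. The vertices of the \emph{arc-and-curve complex} $\AC(\Sigma)$ are the essential arcs and curves, up to isotopies that avoid $Z$. Two vertices are adjacent when they have disjoint representatives. The \emph{complexity} of $L$ is
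$$d_{\AC}(\phi)=\min_{\gamma} d_{\AC}(\gamma,\phi(\gamma)),$$
where $\gamma$ runs over the vertices. Using arcs alone gives the arc complex $\A(\Sigma)$ and a number $d_\A(\phi)\ge d_{\AC}(\phi)$. The following conjecture is quoted in the form given in \cite{Cengiz}; see also \cite{Stas}.

\begin{Conj}[Schleimer]\label{Conjecture}
The complexities of the fibered knots in $M$ are bounded by a number $t(M)$ depending only on $M$, and one can take $t(S^3)=1$.
\end{Conj}

Cengiz \cite[Theorem 1.2]{Cengiz} proved that a fibered knot has $d_\A(\phi)\le 3$ in $S^3$ and in $S^1\times S^2$, and $d_\A(\phi)\le 4$ in a lens space. When the Heegaard genus $g$ of $M$ is at least two, he proved that a fibered knot with $d_{\AC}(\phi)>2g+2$ induces every minimal genus Heegaard surface of $M$, up to isotopy. This threshold grows with $M$. Our main result is that, apart from finitely many exceptions, one constant serves for all three-manifolds.

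\begin{Thm}\label{MainTheorem}
Let $M$ be a closed, connected, orientable three-manifold.
\begin{enumerate}
\item If $M$ is not hyperbolic, then every fibered link in $M$ has $d_{\AC}(\phi)\le 4$.
\item In general, all but finitely many fibered links in $M$, up to isotopy, have $d_{\AC}(\phi)\le 4$.
\item If $M$ is irreducible and non-Haken, then all but finitely many fibered links in $M$, up to isotopy, have $d_{\A}(\phi)\le 4$.
\end{enumerate}
\end{Thm}

No bound is imposed here on the genus of the page or on the number of components. The theorem follows from a description of the induced Heegaard splitting.

\begin{Thm}\label{StructureTheorem}
Let $L\subset M$ be a fibered link with monodromy $\phi$ and induced Heegaard surface $P$.
\begin{enumerate}
\item If $d_\A(\phi)\ge 5$, then $P$ is strongly irreducible.
\item If $d_\A(\phi)\ge 5$, then every fibered link that induces $P$ is isotopic to $L$ in $P$.
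\item If $d_{\AC}(\phi)\ge 5$, then the genus of $P$ is less than a constant $G(M)$ depending only on $M$.
\end{enumerate}
\end{Thm}

The constants in Parts (1) and (2) of both theorems are optimal.

\begin{Thm}\label{SharpTheorem}
\leavevmode
\begin{enumerate}
\item For every $p\ge3$, some non-hyperbolic three-manifold contains infinitely many pairwise non-isotopic fibered knots of genus $p$ that have $d_{\AC}(\phi)=d_\A(\phi)=4$ and induce the same Heegaard surface.
\item There is a fibered knot with $d_{\AC}(\phi)=d_\A(\phi)=4$ whose induced Heegaard surface is weakly reducible.
\end{enumerate}
\end{Thm}

Forgetting the points $Z$ can only decrease distances. We prove the upper bounds with $Z$ and the lower bounds without it, so the results hold under either convention. The knots in Theorem \ref{SharpTheorem}(1) are related by Dehn twists along a torus. We do not know whether $4$ can be lowered to $3$ in Theorem \ref{MainTheorem}(2) if $M$ is hyperbolic, or if links are counted up to homeomorphism.

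Johnson and Rubinstein \cite{JR} observed that arc complex distance at least $15$ forces the induced splitting to be strongly irreducible. The underlying fact, that a disk in $\Sigma\times I$ has nearby projections to the two ends, belongs to Masur and Schleimer's theory of paired holes \cite{MS}. The preprint \cite{Johnson} of Johnson gives a uniqueness theorem for open books of complexity greater than $8-4\chi(\Sigma)$. The model for Theorem \ref{MainTheorem}(2) is Schleimer's theorem \cite{Schleimer} that Heegaard splittings of large genus have the disjoint curve property, which Li \cite{Li1} turned into a finiteness statement. That theorem gives no information about $L$, because every induced splitting has the disjoint curve property. We do borrow from it the use of product regions between parallel normal disks. Our count of saddles is of the kind used in \cite{Cengiz} and \cite{Johnson}, and in the study of braid and open book foliations \cite{BM,IK}.

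We record two consequences. We make no claim about the value of $t(S^3)$.

\begin{Cor}\label{Corollary}
The number $t(M)$ in Conjecture \ref{Conjecture} exists for every $M$. If $M$ has Heegaard genus $g\ge2$, then at most one fibered knot in $M$, up to isotopy, has $d_{\AC}(\phi)>2g+2$.
\end{Cor}

\section{Plan of the paper and proofs of the main theorems}

\noindent\textbf{Notation.} We write $(P,U,V)$ for a Heegaard splitting with surface $P$ and handlebodies $U$ and $V$. It is \emph{weakly reducible} if some essential disks in $U$ and $V$ have disjoint boundaries, and \emph{strongly irreducible} otherwise. A properly embedded annulus in a handlebody is \emph{essential} if it is incompressible and not $\partial$-parallel.
\medskip

Besides geometrization and standard facts about incompressible surfaces, we use the following results.
\begin{enumerate}
\item[(A)] If $M$ contains an incompressible torus, then every fibered link in $M$ has $d_{\AC}(\phi)\le4$ \cite[Proposition 3.1]{Cengiz}.
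\item[(B)] If $M$ is irreducible and atoroidal, then it has finitely many Heegaard splittings of each genus, up to isotopy \cite[Theorem 1.1]{Li1}.
\item[(C)] If $M$ is irreducible and non-Haken, then it has finitely many irreducible Heegaard splittings, up to isotopy \cite{Li2}.
\item[(D)] A strongly irreducible Heegaard surface is isotopic to an almost normal surface in any given triangulation (Rubinstein, Stocking \cite{Stocking}).
\item[(E)] An irreducible Heegaard splitting of an orientable Seifert fibered space over an orientable base is vertical or horizontal \cite{MoriahSchultens}. A horizontal splitting is induced by a fibered knot that is a Seifert fiber. Over $S^2$ with at most three singular fibers, an irreducible vertical splitting has genus at most two.
\end{enumerate}

In Section \ref{Pairs} we study how disks and annuli in the handlebodies of an induced splitting meet the pages. This gives Parts (1) and (2) of Theorem \ref{StructureTheorem}, as Proposition \ref{PairProp}.

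Part (3) takes more work, because a Haken manifold can have strongly irreducible splittings of arbitrarily large genus (see \cite{MSS}). We find a structure that all such splittings contain and that is incompatible with high complexity.

\begin{Def}
Let $Y$ be a disjoint union of $n$ pairs of pants. A \emph{stack of width $n$} for $(P,U,V)$ is an embedded copy of $Y\times[-2,2]$ in $M$ such that
\begin{itemize}
\item it meets $P$ exactly in the five surfaces $Y_j=Y\times\{j\}$, $j=-2,\dots,2$;
\item the products $Y\times[j,j+1]$ lie in $U$ for even $j$ and in $V$ for odd $j$;
\item every annulus of $\partial Y\times[j,j+1]$ is essential in its handlebody.
\end{itemize}
The components of the products $Y\times[j,j+1]$ are called \emph{blocks}.
\end{Def}

The next two statements are proved in Sections \ref{Stacks} and \ref{StackBound}.
\medskip

\noindent\textbf{Proposition \ref{StackExists}.} \emph{There is a constant $G(M)$ such that every strongly irreducible Heegaard splitting of $M$ of genus at least $G(M)$ has a stack of width $13$.}
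\medskip

\noindent\textbf{Proposition \ref{StackProp}.} \emph{If the splitting induced by a fibered link has a stack of width $13$, then $d_{\AC}(\phi)\le4$.}
\medskip

Section \ref{Examples} contains the proof of Theorem \ref{SharpTheorem}. The other results of the introduction need only one more lemma.

\begin{Lem}\label{pA}
If $d_{\AC}(\phi)\ge4$, then $\phi$ is freely isotopic to a pseudo-Anosov map.
\end{Lem}
\begin{proof}
A reducible map moves some essential curve a distance at most one. Suppose that $\phi$ is freely isotopic to a periodic map $\psi$. The orbifold $\Sigma/\psi$ has boundary and negative Euler characteristic, so it contains an essential arc. A lift $a$ of this arc is essential, and $\psi(a)$ equals $a$ or is disjoint from it. The arcs $\psi(a)$ and $\phi(a)$ can be taken to agree outside a collar of $\partial\Sigma$, so some essential curve $c$ misses both. The path $a,\psi(a),c,\phi(a)$ shows that $d_{\AC}(\phi)\le3$.
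\end{proof}

\begin{proof}[Proof of Theorem \ref{StructureTheorem}]
Parts (1) and (2) are Proposition \ref{PairProp}. If $d_{\AC}(\phi)\ge5$, then $P$ is strongly irreducible by Part (1), and it has no stack of width $13$ by Proposition \ref{StackProp}. Proposition \ref{StackExists} now gives Part (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
(1) Suppose that $L\subset M$ has $d_{\AC}(\phi)\ge5$. Its induced surface $P$ is strongly irreducible, so $M$ is irreducible by Haken's lemma \cite{Haken}. By (A), $M$ contains no incompressible torus. If $M$ is not hyperbolic, then by geometrization it is Seifert fibered over $S^2$ with at most three singular fibers. Since $P$ has genus at least four, it is horizontal by (E). By Theorem \ref{StructureTheorem}(2), $L$ is isotopic to a Seifert fiber. Then the exterior of $L$ is Seifert fibered, which contradicts Lemma \ref{pA}.

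(2) By Part (1) we may assume that $M$ is hyperbolic. By Theorem \ref{StructureTheorem}(3) and (B), the fibered links with $d_{\AC}(\phi)\ge5$ induce only finitely many Heegaard surfaces up to isotopy. By Theorem \ref{StructureTheorem}(2), each of these surfaces determines the link and two of its pages. A page determines the fibration up to isotopy.

(3) Argue in the same way, using Theorem \ref{StructureTheorem}(1) and (C) to see that only finitely many Heegaard surfaces occur.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary}]
The first statement follows from Theorem \ref{MainTheorem}(2). By the theorem of Cengiz quoted in the introduction, two fibered knots of complexity greater than $2g+2$ induce isotopic Heegaard surfaces. They are then isotopic by Theorem \ref{StructureTheorem}(2).
\end{proof}

\section{Disks and Annuli in the Induced Splitting}\label{Pairs}

The goal of this section is the following.

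\begin{Prop}\label{PairProp}
Let $L$ be a fibered link with $d_\A(\phi)\ge5$. Then its induced Heegaard surface $P$ is strongly irreducible, and every fibered link that induces $P$ is isotopic to $L$ in $P$.
\end{Prop}

The first two subsections make no assumption on the complexity, and we use them again in Section \ref{StackBound}.

\subsection{Pairs}
Let $(P,U,V)$ be induced by $L$, and write $P=\Sigma_0\cup\Sigma_1$. The fibration identifies $U$ with $\Sigma\times[0,1]$, where each interval over $\partial\Sigma$ is collapsed to a point. We denote the pages in $U$ by $\Sigma_t$, $t\in[0,1]$. For essential arcs or curves $\alpha,\beta$ in two of these pages, $d_U(\alpha,\beta)$ is the distance between their projections to $\Sigma$. Everything we define or prove for $U$ has a counterpart for $V$.

Let $\alpha_i,\beta_i\subset\Sigma_i$ be essential, for $i=0,1$. Going once around the fibration gives
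\begin{equation}\label{loop}
d_{\AC}(\phi)\le d_U(\alpha_0,\alpha_1)+d(\alpha_1,\beta_1)+d_V(\beta_1,\beta_0)+d(\beta_0,\alpha_0),
\end{equation}
where $d$ is distance within a page. For arcs, the same inequality holds in the arc complex.

\begin{Def}
A \emph{$U$-pair} is a pair of essential arcs or curves $\alpha_0\subset\Sigma_0$, $\alpha_1\subset\Sigma_1$ with $d_U(\alpha_0,\alpha_1)\le1$.
\end{Def}

\begin{Obs}\label{four}
By \eqref{loop}, if some $U$-pair is disjoint from some $V$-pair, then $d_{\AC}(\phi)\le4$. If both pairs consist of arcs, then $d_\A(\phi)\le4$.
\end{Obs}

Let $C\subset P$ be a disjoint union of curves that are essential in $P$, transverse to $L$, and disjoint from $Z$. The points of $C\cap L$ are its \emph{nodes}. We call $C$ \emph{taut} if the arcs into which the nodes cut $C$ are essential in their pages. Removing bigons makes any $C$ taut. If $C$ is already taut, then an essential curve $c$ disjoint from $C$ can be made taut without crossing $C$. Indeed, the disk cut off from a page by an inessential arc of $c$ contains no point of $C$.

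\subsection{Counting saddles}
Let $F\subset U$ be an essential disk or an incompressible annulus, with taut boundary. Isotope $F$ rel boundary so that it is a sector of a meridian disk of $L$ near each node, and so that $t$ is a Morse function on $F\setminus L$ with distinct critical values. For regular $t$, each node is an endpoint of exactly one arc of $F\cap\Sigma_t$. We call the arcs at $t=0$ \emph{initial} and those at $t=1$ \emph{final}.

Since $F$ is orientable, a singular level component that meets $L$ is of one of two kinds.
\begin{itemize}
\item A \emph{cross} joins a saddle to four distinct nodes. Here two arcs are replaced by two arcs.
\item An \emph{arc with a loop} joins a saddle to two nodes. Here an arc splits off or absorbs a circle.
\end{itemize}
If the loop is trivial in $F$, then it is trivial in the page, so the isotopy class of the arc rel endpoints does not change. Call the remaining saddles of these two kinds \emph{active}. The \emph{valence} of a node is the number of active saddles joined to it.

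After projection to $\Sigma$, an arc just before a saddle can be pushed off all the arcs just after it, and conversely. The push moves endpoints only slightly, so it avoids $Z$. Consequently:
\begin{equation}\label{low}
\text{the initial and final arcs at a node of valence at most one form a $U$-pair.}
\end{equation}

\begin{Def}
An annulus $F$ with nodes is a \emph{ladder} if every node has valence two and all active saddles are crosses, each of one of two types. An \emph{early} cross turns two initial arcs into two intermediate arcs, called \emph{rungs}. A \emph{late} cross turns two rungs into two final arcs. We also require that the rungs be spanning arcs that cut $F$ into squares, one around each cross.
\end{Def}

Here arcs are followed through the inactive critical points. Each square of a ladder has two sides on $\partial F$, and these two sides lie in the same page.

\begin{Lem}\label{count}
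Let $F$ be as above, with $2n$ nodes.
\begin{enumerate}
\item If $F$ is a disk, then either $n=1$ and both nodes have valence zero, or at least four nodes have valence one. In particular, $\partial F$ contains a $U$-pair of arcs.
\item If $F$ is an annulus and $n>0$, then either some node has valence at most one, or $F$ is a ladder.
\end{enumerate}
\end{Lem}
\begin{proof}
An essential disk has $n>0$, because pages are incompressible. Let $m$ be the number of crosses, $q$ the number of arcs with a loop, and $q'$ the number of the latter that are active. Let $F^\circ$ be the union of the level components that meet $L$, together with a thin band of level circles beyond each loop. This is a subsurface with $\chi(F^\circ)=n-m-q$, and each of its components contains a component of $\partial F$. Filling in the disks bounded by its $q-q'$ trivial boundary circles gives a subsurface $F^+$ with
$$\chi(F^+)=n-m-q'.$$
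The sum of all valences is $4m+2q'$.

If $F$ is a disk, then $q'=0$ and $F^+=F$, so the valences of the $2n$ nodes sum to $4n-4$. If a node has valence zero, its initial and final arcs have the same endpoints and make up $\partial F$, so $n=1$. This proves (1).

If $F$ is an annulus, then $F^+$ is a union of annuli. So $m+q'=n$, and the valences sum to $4n-2q'$. Suppose that no node has valence at most one. Then $q'=0$, $F^+=F$, and every valence is two.

Consider the crosses in order of height. Suppose that one of them involves an initial arc and an arc created by an early cross. Each resulting arc then joins a node that has met two crosses to a node that has met one. Such an arc can meet no further cross, so the second node has valence one, a contradiction. Hence every cross is early or late. It follows that $F=F^+$ is assembled from squares, each with rungs as two opposite sides, and that each rung lies on two squares. The squares therefore form a cyclic chain, and the rungs are spanning arcs.
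\end{proof}

We also need a well-known fact.

\begin{Lem}\label{disk}
A disjoint union of essential annuli in a handlebody of genus at least two is disjoint from some essential disk.
\end{Lem}
\begin{proof}
Choose an essential disk that meets the annuli minimally, and suppose that the intersection is not empty. By innermost circle and outermost arc arguments, it consists of spanning arcs of the annuli. An outermost subdisk is then a $\partial$-compressing disk for one of the annuli. The $\partial$-compression gives a disk that can be pushed off all the annuli. It is essential because the annulus is essential.
\end{proof}

\subsection{Proof of Proposition \ref{PairProp}}
If essential disks in $U$ and $V$ have disjoint boundaries, make the union of the boundaries taut. Lemma \ref{count}(1) and Observation \ref{four} give $d_\A(\phi)\le4$. Hence $P$ is strongly irreducible.

Now let $L'$ be another fibered link that induces $P$, with $P=\Sigma_0'\cup\Sigma_1'$. Isotope $L'$ in $P$ to meet $L$ minimally. Then $L'$ is taut, and the arcs of $L\cap\Sigma_i'$ are essential in $\Sigma'_i$. In the product structures that $L'$ gives to $U$ and $V$, an essential arc in $\Sigma_i'$ sweeps out an essential disk, and an essential curve sweeps out an incompressible annulus.
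\medskip

\noindent\textbf{Case 1.} $L\cap L'\neq\emptyset$. We will find a $U$-pair of arcs in the interior of $\Sigma_1'$. By symmetry there is then a $V$-pair of arcs in the interior of $\Sigma_0'$, and Observation \ref{four} gives a contradiction.

Consider curves $k_0\cup k_1$ with the following properties:
\begin{itemize}
\item $k_i$ is a properly embedded arc in $\Sigma_i'$, and $k_0\cup k_1$ bounds an essential disk in $U$;
\item $k_0$ misses $L$ and is parallel to an arc $k$ of $L\cap\Sigma_0'$, through a rectangle in $\Sigma'_0$ whose interior misses $L$.
\end{itemize}
Such curves exist. Choose one with the fewest nodes, and let $\kappa$ be the arc between consecutive nodes that contains $k_0$.

We check that this curve is taut. If an arc other than $\kappa$ is inessential, the disk that it cuts off misses $L'$, and pushing $k_1$ across this disk removes nodes. Suppose that $\kappa$ is the only inessential arc. Since $L'$ is taut and $k_0$ is essential in $\Sigma_0'$, the disk cut off by $\kappa$ meets $L'$ in exactly two arcs, which run from the endpoints of $k_0$ to $L$. Between them lies a rectangle joining $k_0$ to an arc of $L\cap\Sigma_0'$. Pushing $\kappa$ across the disk therefore gives a curve of the same kind with fewer nodes. Both possibilities contradict our choice.

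Apply Lemma \ref{count}(1). If four nodes have valence one, then one of them is not an endpoint of $\kappa$, and \eqref{low} gives a $U$-pair inside $k_1$. Otherwise the curve consists of $\kappa$ and one arc $\beta\subset k_1$, with $d_U(\kappa,\beta)=0$. Extend the two components of $\kappa\cap\Sigma_1'$ to $L$, along the ends of the rectangle between $k_0$ and $k$. This gives arcs $\sigma,\sigma'$ in the page that contains $\kappa$. Since $\kappa$ is homotopic to the concatenation of $\sigma$, $k$ and $\sigma'$, one of the two, say $\sigma$, is essential. A small push moves $\sigma$ off $\kappa$ and into the interior of $\Sigma_1'$. Then $\sigma$ and $\beta$ form the required $U$-pair.
\medskip

\noindent\textbf{Case 2.} $L\cap L'=\emptyset$. Suppose that some component of $L$ is essential in a page of $L'$, say in $\Sigma_0'$. Push it slightly off $L$ to a curve $c$. It cobounds an incompressible annulus in $U$ with an essential curve $c'\subset\Sigma_1'$, which we make taut inside $\Sigma_1'$. The curves $c$ and $c'$ are not parallel in $P$. A curve in $P\setminus L$ that is homotopic in $U$ to a component of $L$ is parallel to that component, so $c'$ has nodes. As $c$ has none, the annulus is not a ladder. By Lemma \ref{count}(2), $c'$ contains a $U$-pair of arcs.

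An essential arc of $\Sigma_1'$ disjoint from $c'$ sweeps out an essential disk in $V$ that misses $c'$. Make its boundary taut without crossing $c'$. Lemma \ref{count}(1) and Observation \ref{four} again give a contradiction.

Thus every component of $L$ is parallel to a component of $L'$. No two components of $L$ are parallel, so $L$ is isotopic to a sublink of $L'$. Since $L$ separates $P$ and no proper sublink of $L'$ does, $L$ is isotopic to $L'$. \qed

\section{Stacks in Splittings of Large Genus}\label{Stacks}

This section does not involve fibered links. We prove the following.

\begin{Prop}\label{StackExists}
There is a constant $G(M)$ such that every strongly irreducible Heegaard splitting of $M$ of genus at least $G(M)$ has a stack of width $13$.
\end{Prop}

Most of a large almost normal surface can be shifted to nearby parallel sheets. The difficulty is to find essential subsurfaces that are disjoint from their own shifts. We find them with an equivariant map to a circle.
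\medskip

\noindent\textbf{Assumption.} Fix a simplicial triangulation of $M$. A quantity is \emph{bounded} if it is bounded in terms of this triangulation alone. Let $(P,U,V)$ be strongly irreducible of genus $g\ge2$. By (D), we assume that $P$ is made of normal disks and at most one exceptional piece, which is an octagon or a pair of normal disks joined by a tube.

\subsection{Shifts}
Two points of $P$ on an edge are \emph{neighbors} if they are consecutive. Two normal arcs in a face, or two normal disks in a tetrahedron, are \emph{neighbors} if they have the same type and the product region between them contains no other part of $P$. The region between neighbors lies in $U$ or in $V$. Choose compatible product structures on all these regions. Subdivide each normal disk by coning from a central point, compatibly with the product structures.

Let $P_U$ be the union of the closed normal disks that have a neighbor across $U$. Following the product fibers gives a free simplicial involution $\tau_U$ of $P_U$. We use the same symbol for passing to the neighbor across $U$ of a point on an edge or of a normal arc. Define $P_V$ and $\tau_V$ likewise.

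The normal disks fall into a bounded number of maximal chains of neighbors. Let $W$ be the union of the closed normal disks that have at least two members of their chain on each side. Only a bounded number of pieces of $P$ lie outside $W$. The five \emph{shifts}
$$\gamma_{-2}=\tau_U\tau_V,\quad \gamma_{-1}=\tau_V,\quad\gamma_0=\mathrm{id},\quad\gamma_1=\tau_U,\quad\gamma_2=\tau_V\tau_U$$
are embeddings of $W$ in $P$.

\begin{Lem}\label{circle}
There is a map $f$ from the union of the normal disks to $\RR/6\ZZ$ such that
\begin{enumerate}
\item $f\circ\tau_U=-f$ on $P_U$, and $f\circ\tau_V=2-f$ on $P_V$;
\item $f$ is linear on each triangle of the subdivision, with values in $\frac12+\ZZ$ at the vertices;
\item $f$ takes integer values at a bounded number of points of each normal arc.
\end{enumerate}
\end{Lem}
\begin{proof}
On each edge of the triangulation, give the first point of $P$ the value $\frac12$, and define values at the later points successively by the two rules in (1). This gives a function $f_0$ on the points of $P$ in the one-skeleton, with values in $\frac12+\ZZ$.

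Let $\Lambda$ be the group of integer functions $\lambda$ on oriented normal arcs such that
\begin{itemize}
\item reversing an arc, or passing to a neighbor, changes the sign of $\lambda$;
\item the sum of $\lambda$ around each normal disk is zero.
\end{itemize}
The coboundary $\delta f_0$ lies in $\Lambda$. An element of $\Lambda$ is determined by its value on one arc of each type. So $\Lambda$ is a subgroup of $\ZZ^k$, with $k$ bounded, defined by linear equations with coefficients in $\{0,\pm1\}$. There are finitely many such subgroups, and $6\Lambda$ has finite index in each. Hence there is $\lambda\in\delta f_0+6\Lambda$ whose values are bounded.

On the corners of a normal disk there is a real function that is congruent to $f_0$ modulo $6$ and has coboundary $\lambda$. It is unique up to adding a multiple of $6$. Give the central point the value of one corner, using corresponding corners throughout each chain. Extend linearly and reduce modulo $6$. The resulting maps agree along normal arcs and satisfy (1) and (2). On a normal arc $a$ there are exactly $|\lambda(a)|$ points with integer value, which gives (3).
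\end{proof}

Let $\Gamma$ be the set of points of $W$ at which $f$ is an integer. By (2) it is a compact one-manifold, and its endpoints lie on the pieces of $P$ outside $W$. The preimages in $W$ of the six intervals $(k,k+1)$ will be called \emph{chambers}.

By (1), the shifts act on the values of $f$ by sending $x$ to $x-2$, $2-x$, $x$, $-x$ and $x+2$. For $x\in\frac12+\ZZ$, these five numbers are distinct modulo $6$. Therefore
\begin{equation}\label{disjoint}
\text{the five shifts of any one chamber are pairwise disjoint.}
\end{equation}

\subsection{Pairs of pants in a chamber}
Let $\Omega$ be the union of the closed pieces of $P$ outside $W$ and the arc components of $\Gamma$. By Lemma \ref{circle}(3) the number of these arcs is bounded, so $\Omega$ is a complex with a bounded number of cells. Let $S$ be the complement in $P$ of a thin open regular neighborhood of $\Omega$. Then $S$ lies in the interior of $W$ and meets $\Gamma$ in closed curves. There is a bounded number $C$ with
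$$|\partial S|\le C,\qquad -\chi(S)\ge 2g-2-C.$$
Call a curve in $S$ \emph{robust} if it does not separate its component of $S$, or separates it into two parts of positive genus.

\begin{Lem}\label{pants}
If $g\ge C+40$, then the interior of $S$ contains $13$ disjoint pairs of pants that lie in one chamber and have robust boundary curves.
\end{Lem}
\begin{proof}
Choose a pants decomposition of the components of $S$ with negative Euler characteristic. Choose it to contain one curve from each isotopy class of components of $\Gamma$ that are essential in $S$, and to cross no component of $\Gamma$. It has at least $2g-2-C$ pairs of pants.

At most $C$ of these have a boundary curve that is not robust. Indeed, a planar component of $S$ with $k$ boundary circles contains fewer than $k$ pairs of pants. In a component of positive genus, consider the maximal planar parts cut off by curves of the decomposition, counting collars of boundary circles among the candidates. These parts are disjoint. One that contains $k$ circles of $\partial S$ contains $k-1$ pairs of pants and is adjacent to one more.

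At least $2g-2-2C\ge78$ pairs of pants remain. In each of them, the components of $\Gamma$ are trivial or peripheral, so we can shrink it to a neighborhood of a spine that misses $\Gamma$. It then lies in a chamber, and one of the six chambers contains at least $13$ of them.
\end{proof}

\subsection{Proof of Proposition \ref{StackExists}}
Set $G(M)=C+40$, and let $Y$ be the union of the pairs of pants in Lemma \ref{pants}. By \eqref{disjoint}, the surfaces $Y_j=\gamma_j(Y)$ are pairwise disjoint. The product fibers between them therefore form an embedded copy of $Y\times[-2,2]$. It remains to show that each annulus $A$ of $\partial Y\times[j,j+1]$ is essential.

Write $\partial A=c\cup\tau(c)$, where $\tau$ is $\tau_U$ or $\tau_V$, and $c$ is the boundary curve whose level is closer to $0$. Let $O$ be the interior in $P$ of the domain of $\tau$. It is $\tau$-invariant. The curve $c$ is robust in a shifted copy $S'\subset O$ of $S$, and $\tau(c)$ is robust in $\tau(S')$. In particular, neither curve bounds a disk in $P$.

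Suppose that $A$ is parallel, through a solid torus $T$, to an annulus $R\subset P$. Product fibers do not cross $A$. So the fibers that start in $O\cap R$ stay in $T$, and $O\cap R$ is $\tau$-invariant. Let $R_0$ be its component containing $c$. Then $R_0$ also contains $\tau(c)$, since otherwise $c$ would cut off from $S'$ a subsurface of $R$, which is planar. Thus $R_0\to R_0/\tau$ is a connected double cover, and some simple closed curve in $R_0/\tau$ has connected preimage. The fibers over this curve form a M\"obius band in $T$ with boundary in $R$. The boundary is a simple curve in $R$ that represents a square in $\pi_1(T)=\pi_1(R)\cong\ZZ$, so it bounds a disk in $R$. This gives a projective plane in $T$, which is impossible. Hence none of the annuli is $\partial$-parallel.

Finally, suppose that $A$ is compressible, and say $A\subset U$. Then both curves of $\partial A$ bound essential disks in $U$. One of them also bounds an annulus $A'\subset V$ of our collection. If $A'$ is compressible, this curve bounds a disk in $V$ as well. If not, then $A'$ is essential, and the curve is disjoint from an essential disk in $V$ by Lemma \ref{disk}. Either conclusion contradicts strong irreducibility. \qed

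\section{Stacks and the Complexity}\label{StackBound}

We now return to induced splittings and prove the following.

\begin{Prop}\label{StackProp}
If the splitting induced by a fibered link has a stack of width $13$, then $d_{\AC}(\phi)\le4$.
\end{Prop}

The annuli on the two sides of $\partial Y_0$ will turn out to be ladders. If the two rungs at some node were essential arcs, they would give the bound at once. Rungs can be inessential, however, and we use the pairs of pants to deal with this.
\medskip

\noindent\textbf{Assumption.} Throughout this section, $(P,U,V)$ is induced by $L$ and has a stack of width $13$. We isotope the stack so that $\bigcup_j\partial Y_j$ is taut, and we suppose for a contradiction that $d_{\AC}(\phi)\ge5$.

\subsection{The annuli are ladders}

\begin{Clm}\label{outside}
There is a $V$-pair of arcs $(b_0,b_1)$ disjoint from $Y_0\cup Y_1$, and a $U$-pair of arcs $(a_0,a_1)$ disjoint from $Y_{-1}\cup Y_0$. Consequently $Y_0\cup Y_1$ contains no $U$-pair, and $Y_{-1}\cup Y_0$ contains no $V$-pair.
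\end{Clm}
\begin{proof}
By Lemma \ref{disk}, some essential disk in $V$ misses the annuli $\partial Y\times([-1,0]\cup[1,2])$. It cannot lie in a block, because the top and bottom of a block are incompressible in the block. So its boundary misses $Y_0\cup Y_1$, and it can be made taut without entering $Y_0\cup Y_1$. Lemma \ref{count}(1) gives $(b_0,b_1)$. The pair $(a_0,a_1)$ is found symmetrically. The last statement follows from Observation \ref{four}.
\end{proof}

We state the next two claims for $Y\times[0,1]\subset U$. They hold equally for $Y\times[-1,0]\subset V$. Put the annuli $\partial Y\times[0,1]$ in the position described in Section \ref{Pairs}, with all critical values distinct.

\begin{Clm}\label{middle}
Every annulus of $\partial Y\times[0,1]$ is a ladder. There is a page $\Sigma_t$ that meets these annuli in the full set of rungs, together with trivial circles. Moreover, there are an initial arc $e_0$ and a final arc $e_1$ whose projections to $\Sigma_t$ can each be isotoped off all the rungs.
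\end{Clm}
\begin{proof}
Suppose that one of the annuli has no nodes. Its boundary curves have isotopic projections to $\Sigma$. If these are essential and the curves lie in different pages, they form a $U$-pair, contrary to Claim \ref{outside}. Otherwise the curves lie in one page, possibly after pushing a peripheral curve across $L$. The annulus is then $\partial$-parallel \cite[Corollary 3.2]{Wald}, which is also excluded. So each annulus has nodes. By \eqref{low}, Claim \ref{outside} and Lemma \ref{count}(2), it is a ladder.

If some late cross were lower than some early cross, a page between them would contain disjoint copies of a final arc and an initial arc. These two arcs would form a $U$-pair in $Y_0\cup Y_1$. So we can choose a regular value $t$ above all early crosses and below all late ones. The arcs in $\Sigma_t$ are exactly the rungs. The circles miss the rungs, so they are trivial in the annuli and hence in $\Sigma_t$.

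Between the highest early cross and the lowest late cross, the system of rungs changes only by isotopy. We may therefore take $e_0$ to be an initial arc of the highest early cross, and $e_1$ a final arc of the lowest late cross.
\end{proof}

Remove the trivial circles by an isotopy of the annuli that fixes their boundaries and the rungs. From now on, rungs are arcs in $\Sigma_t$.

\subsection{Most blocks are vertical}
Call a block $Q$ of $Y\times[0,1]$ \emph{vertical} if its product structure can be chosen so that $\Sigma_t\cap Q=(L\cap Q\cap Y_0)\times[0,1]$.

\begin{Clm}\label{vertical}
At most two blocks of $Y\times[0,1]$ are not vertical.
\end{Clm}
\begin{proof}
Fix copies of $e_0$ and $e_1$ in $\Sigma_t$ that miss the rungs. Each meets at most one block. Let $Q$ be a block that meets neither, let $\partial_hQ=Q\cap(Y_0\cup Y_1)$, and set $F=\Sigma_t\cap Q$. Every component of $F$ has a rung in its boundary. The surface $F$ is incompressible in $Q$, because $\Sigma_t$ is incompressible and a disk in its interior contains no rung.

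Suppose that $\Delta\subset Q$ is a disk whose boundary consists of an arc $\beta=\Delta\cap F$ and an arc $\alpha\subset\partial_hQ$. The arc $\alpha$ lies in a page $\Sigma_i$, with $i\in\{0,1\}$, and the projections of $\alpha$ and $\beta$ are isotopic rel endpoints. If they are essential, then $\alpha$ and $e_{1-i}$ form a $U$-pair, since $\beta$ misses our copy of $e_{1-i}$. This contradicts Claim \ref{outside}. So $\alpha$ and $\beta$ cut off disks from their pages, along the same arc $w\subset L$. By tautness the first disk contains no arc of $\partial Y_0\cup\partial Y_1$, so $w$ contains none of their nodes. The second disk therefore contains no rung, and it lies in $F$. Thus $F$ has no non-trivial $\partial$-compression towards $\partial_hQ$.

It follows that the double of $F$ along $F\cap\partial_hQ$ is incompressible in the double of $Q$ along $\partial_hQ$. The latter is the product of a pair of pants with a circle, and the doubled rungs are isotopic to circle fibers. Each component of the doubled surface is therefore an annulus. If a component $F'$ of $F$ meets $\partial_hQ$ in $s>0$ arcs, then $2\chi(F')-s=0$. So $F'$ is a disk and $s=2$. In other words, $F'$ is a rectangle bounded by two rungs, an arc of $L\cap Y_0$, and an arc of $L\cap Y_1$. Disjoint rectangles of this kind are vertical in a suitable product structure.
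\end{proof}

\subsection{Choosing a polygon}
The arcs of $L\cap Y_0$ are essential in $Y_0$, by tautness, and they meet every component of $\partial Y_0$, by Claim \ref{middle}. Hence they cut each pair of pants into disks. The boundary of such a disk alternates between arcs of $L$, which we call \emph{sides}, and arcs of $\partial Y_0$, which we call \emph{exits}. Since a pair of pants has negative Euler characteristic, one of its disks has at least three sides. Choose one such \emph{polygon} in each of the $13$ components of $Y_0$.

Each polygon lies in $\Sigma_0$ or $\Sigma_1$. Lift it to the universal cover of that page. Its sides then lie on distinct boundary lines. Otherwise an arc joining two sides would cut off a disk containing an exit, whereas exits are essential.

Say that a polygon is \emph{adjacent} to an essential arc $b$ in the same page if some lift of the polygon meets both boundary lines joined by a lift of $b$. At most two of our polygons are adjacent to a given arc. For if three disjoint lifted polygons met the same two lines, the middle one would be confined to a rectangle between the other two, and could not reach a third line.

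Thus at most eight polygons are adjacent to one of $a_0,a_1,b_0,b_1$. By Claim \ref{vertical} and its counterpart in $V$, at most four lie on a block that is not vertical. Since $8+4<13$, we obtain the following.

\begin{Clm}\label{polygon}
There is a polygon $h$ that is adjacent to none of $a_0,a_1,b_0,b_1$, and such that both blocks containing $h$ are vertical. \qed
\end{Clm}

\subsection{Proof of Proposition \ref{StackProp}}
Each side $k$ of $h$ spans a vertical rectangle in the block in $U$. This rectangle lies in $\Sigma_t$, so the rungs at the two endpoints of $k$ are parallel. Call $k$ \emph{$U$-trivial} if these rungs are inessential in $\Sigma_t$. Define \emph{$V$-trivial} in the same way.

Suppose that a side is neither $U$-trivial nor $V$-trivial. Let $c_0,c_1$ be the initial and final arcs at one of its endpoints. The two rungs there are essential, so $d_U(c_0,c_1)\le2$ and $d_V(c_0,c_1)\le2$. Then \eqref{loop} gives $d_{\AC}(\phi)\le4$, a contradiction. Since $h$ has at least three sides, two of them, $k$ and $k'$, are therefore trivial for the same handlebody. By symmetry, assume that they are $U$-trivial and that $h\subset\Sigma_0$.

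Let $h^+\subset Y_1$ be the other end of the product $h\times[0,1]$. An exit of $h$ and the corresponding exit of $h^+$ are opposite sides of a square of a ladder, so $h^+$ also lies in $\Sigma_0$. Lift $h\times[0,1]$ to the universal cover of $U$. Its ends are disjoint polygons $\wt h$ and $\wt h^+$ in the universal cover $\wt\Sigma_0$ of $\Sigma_0$. A side of $h$ is $U$-trivial exactly when the corresponding sides of $\wt h$ and $\wt h^+$ lie on the same boundary line.

So $\wt h$ and $\wt h^+$ both meet the lines $\ell$ and $\ell'$ determined by $k$ and $k'$. Choose an arc from $\ell$ to $\ell'$ in each of the two polygons. These arcs, with segments of $\ell$ and $\ell'$, bound a rectangle $\rho\subset\wt\Sigma_0$.

Let $k''$ be a third side of $h$. Two disjoint connected subsets of $\wt\Sigma_0$ cannot meet the same three boundary lines: a tripod in the first would cut $\wt\Sigma_0$ into parts that each meet only two of the lines. Hence $k''$ is not $U$-trivial. Let $x$ be an endpoint of $k''$, let $r$ be the projection to $\Sigma_0$ of the rung at $x$ in $U$, and let $c_1\subset\partial Y_0\cap\Sigma_1$ be the final arc at $x$. Then $r$ is essential, and $(r,c_1)$ is a $U$-pair.

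The arc $b_0$ misses $h$ and $h^+$. A lift of $b_0$ that met $\rho$ would therefore lie inside $\rho$ and, being essential, would join $\ell$ to $\ell'$. This is impossible, because $h$ is not adjacent to $b_0$. So no lift of $b_0$ meets the connected set $\wt h\cup\rho\cup\wt h^+$. This set contains both endpoints of a lift of $r$. Hence $r$ is homotopic rel endpoints to a path that misses $b_0$. By the bigon criterion, it can be isotoped off $b_0$ rel endpoints.

Finally, $c_1$ misses $b_1$, because $c_1\subset Y_0$. Applying \eqref{loop} to the pairs $(r,c_1)$ and $(b_0,b_1)$ gives $d_{\AC}(\phi)\le4$. This contradiction completes the proof. \qed

\section{Fibered Knots of Complexity Four}\label{Examples}

In this section we prove Theorem \ref{SharpTheorem}. The lower bound comes from the familiar use of large subsurface projections to control geodesics; compare \cite{IJK}.

\subsection{A lower bound}
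In this subsection we forget the points $Z$. Let $X$ be a connected subsurface of positive genus in the interior of $\Sigma$, with essential boundary curves. A vertex of $\AC(\Sigma)$ \emph{misses} $X$ if it has a representative disjoint from $X$, and it \emph{cuts} $X$ otherwise. For vertices $u,v$ that cut $X$, let $d_X(u,v)$ be the diameter of the union of their projections to the curve complex of $X$.

We use the bounded geodesic image theorem of Masur and Minsky in the following form. There is a constant $B=B(\Sigma)$ such that $d_X(u,v)\le B$ whenever $u$ and $v$ are joined by a geodesic of $\AC(\Sigma)$ all of whose vertices cut $X$. For the curve complex this is \cite[Theorem 3.1]{MM2}. To pass to $\AC(\Sigma)$, recall that the curve complex is hyperbolic \cite{MM1} and that its inclusion in $\AC(\Sigma)$ is a quasi-isometry. The vertices of our geodesic within a fixed large distance of $\partial X$ lie in a segment of bounded length, whose projection is bounded. Each of the two remaining segments stays close to a geodesic of the curve complex that is far from $\partial X$, and the cited theorem applies to that geodesic.

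\begin{Lem}\label{lower}
Let $X_j$, $j\in\ZZ/4$, be subsurfaces as above such that no vertex misses both $X_j$ and $X_{j+1}$. Let $g_j$ and $h_j$ be homeomorphisms supported in $X_j$, with $g_j$ pseudo-Anosov on $X_j$, and set $f_j=h_jg_j^N$. For all large $N$, the map $\phi=f_1f_2f_3f_4$ has $d_{\AC}(\phi)\ge4$.
\end{Lem}
\begin{proof}
For $j\ge0$, set $F_j=f_1\cdots f_j$ and $X_j'=F_j(X_j)$, and let $\Miss_j$ be the set of vertices that miss $X_j'$. Since $X'_{j+1}=F_j(X_{j+1})$, we have $\Miss_j\cap\Miss_{j+1}=\emptyset$.

The map $F_{j-1}^{-1}$ takes $X'_{j-1},X'_j,X'_{j+1}$ to $X_{j-1},X_j,f_j(X_{j+1})$. The vertices that miss $X_{j\pm1}$ have bounded projection to $X_j$, because they are disjoint from $\partial X_{j\pm1}$, which cuts $X_j$. A pseudo-Anosov map acts on the curve complex with positive translation length \cite{MM1}. So for large $N$,
\begin{equation}\label{large}
d_{X_j'}(u',v')>3B\quad\text{for all } j\ge1,\ u'\in\Miss_{j-1},\ v'\in\Miss_{j+1}.
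\end{equation}

We claim that, for $i<j<k$, every geodesic from $u\in\Miss_i$ to $v\in\Miss_k$ meets $\Miss_j$. We induct on $k-i$. Take a shortest path from $u$ to $\Miss_{j-1}$, ending at $u'$. If it contained a vertex of $\Miss_j$, it would meet $\Miss_{j-1}$ strictly before that vertex, by induction or because $i=j-1$. This is impossible, so $d_{X'_j}(u,u')\le B$. In the same way, $d_{X'_j}(v,v')\le B$ for some $v'\in\Miss_{j+1}$. By \eqref{large} we get $d_{X_j'}(u,v)>B$, which proves the claim.

Fix $u\in\Miss_0$. A geodesic from $u$ to $\Miss_k$ meets $\Miss_{k-1}$ before its last vertex, so $d_{\AC}(u,\Miss_k)\ge k$ for all $k$. As $\phi^n(u)\in\Miss_{4n}$, every vertex $v$ satisfies
$$n\,d_{\AC}(v,\phi(v))\ge d_{\AC}(v,\phi^n(v))\ge 4n-2d_{\AC}(u,v).$$
Divide by $n$ and let $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{SharpTheorem}(1)}
Take a round disk and the cross formed by its two diagonal diameters. Remove a small open disk from each of the four sectors, and call these holes north, east, south and west. Let $D$ be the resulting planar surface. Form $\Sigma$ by attaching a connected surface $\Sigma^*$ of genus $p-3$ along all four holes. Then $\Sigma$ has genus $p$ and one boundary component.

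Smoothing the cross in the two possible ways gives two systems of essential arcs with the same four endpoints. The system $R_0=R_2=a\cup a'$ cuts off the north and south holes, and $R_1=R_3=b\cup b'$ cuts off the east and west holes. Let $X_j$ be the complement of an open regular neighborhood of $\partial\Sigma\cup R_j$. It is connected, of positive genus, and has three essential boundary curves. Up to isotopy, $X_0$ is the union of $\Sigma^*$ with a horizontal bar containing the east and west holes. Similarly, $X_1$ is the union of $\Sigma^*$ with a vertical bar containing the north and south holes.

\begin{Clm}\label{fill}
No essential arc or curve misses both $X_0$ and $X_1$.
\end{Clm}
\begin{proof}
Such an arc or curve lies in $D$, and it can be isotoped in $D$ off either bar. So it separates neither east from west nor north from south. In particular, it is not parallel to a hole. The outer boundary curves of the two bars meet minimally in four points, and they cut $D$ into a disk and five boundary collars. Our arc or curve can be made disjoint from both, so it is trivial or lies in the collar of $\partial\Sigma$. Either way it is inessential.
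\end{proof}

Each $X_j$ is filled by two curves that each bound a one-holed torus. Thurston's construction \cite{Thurston} gives a pseudo-Anosov map $g_j$ of $X_j$ that is a product of Dehn twists along these null-homologous curves. Let $e\subset X_0$ be a curve that runs along the horizontal bar from the west hole to the east hole and closes up in $\Sigma^*$. It crosses $b$ once, so $[e]\ne0$ in $H_1(\Sigma)$. Let $h_2$ be the Dehn twist along $e$, and set $h_4=h_2^{-1}$ and $h_1=h_3=\mathrm{id}$.

Take $\phi$ and $F_j$ as in Lemma \ref{lower} and its proof, so that $d_{\AC}(\phi)\ge4$. Since $f_j$ fixes $R_j$, consecutive arcs in the sequence
$$a,\quad F_1(b),\quad F_2(a),\quad F_3(b),\quad F_4(a)=\phi(a)$$
are disjoint after a small push. Hence $d_{\AC}(\phi)=d_\A(\phi)=4$. Let $K\subset M$ be the fibered knot with monodromy $\phi$. As $\phi$ acts trivially on homology, $H_1(M)\cong H_1(\Sigma)$.

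Write the exterior of $K$ as $\Sigma\times[0,4]/(x,0)\sim(\phi(x),4)$. For $j=0,\dots,3$, let $\Delta_j\subset\Sigma\times[j,j+1]$ be the disk with one saddle that runs from $F_j(R_j)$ to $F_j(R_{j+1})=F_{j+1}(R_{j+1})$. Extended to $K$, these four disks form a closed connected surface $T\subset M$ with four vertices, eight edges and four faces. Color the endpoints of the cross alternately with two colors, and orient every arc from the first color to the second. These orientations are compatible with the saddles, so $T$ is orientable. Thus $T$ is a torus. It is non-separating, because a closed curve in $\Sigma$ crosses $R_0$ exactly once. In particular, $M$ is not hyperbolic.

Let $P$ be the union of the pages at levels $1$ and $3$. It meets $T$ in two curves. One of them, $z$, consists of $b=f_1(b)$ at level $1$ and $f_1f_2(b)$ at level $3$. Twists along null-homologous curves contribute nothing to its homology class, so $[z]=\pm[e]\neq0$ in $H_1(M)$. The same holds for the other curve, so the two are parallel in $T$.

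Let $\tau$ be the Dehn twist of $M$ along $T$ in the direction of $z$. We can choose it to preserve $P$. It acts on the free abelian group $H_1(M)$ by
$$y\longmapsto y\pm(y\cdot T)\,[z].$$
Since $T$ is non-separating, this action has infinite order. The knots $\tau^n(K)$ all have complexity $4$ and induce $P$.

Suppose that $\tau^n(K)$ is isotopic to $K$. Then $\tau^n$ is isotopic to a homeomorphism that preserves $K$. By Lemma \ref{pA}, $M\setminus K$ is hyperbolic, so its mapping class group is finite. Since $H_1(M\setminus K)$ surjects onto $H_1(M)$, the action of $\tau^n$ on $H_1(M)$ has finite order. Hence $n=0$, and the knots $\tau^n(K)$ are pairwise non-isotopic. \qed

\subsection{Proof of Theorem \ref{SharpTheorem}(2)}
Now draw two disjoint crosses in a disk, each with four endpoints on the boundary. Make a hole in each of the seven complementary regions, and form $\Sigma$ by attaching a connected surface along all seven holes. Let $R_0,R_1$ be the smoothings of the first cross, and $R_2,R_3$ those of the second. Define $X_j$ as before.

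A neighborhood of the union of $\partial\Sigma$ with either cross is a copy of $D$ with connected complement. So Claim \ref{fill} applies to the pairs $X_0,X_1$ and $X_2,X_3$. Consider an arc or curve that misses both $X_1$ and $X_2$. It lies in the planar part of $\Sigma$, and it does not separate two holes that lie in one complementary region of $R_1$, or in one of $R_2$. The four disjoint arcs of $R_1\cup R_2$ cut the disk into five regions, each containing a hole. Any two adjacent regions lie in one complementary region of $R_1$ or of $R_2$. So all seven holes lie on the same side, and the arc or curve is inessential. The same holds for $X_3$ and $X_0$.

Lemma \ref{lower}, with every $h_j$ equal to the identity, now gives a monodromy with $d_{\AC}(\phi)\ge4$. Arcs of the systems $F_j(R_j)$ again give a path of length four, so $d_{\AC}(\phi)=d_\A(\phi)=4$.

The disks $\Delta_0$ and $\Delta_2$ are defined as before. Extend them vertically in both directions until they reach the pages at levels $\frac32$ and $\frac72$. They then lie on opposite sides of the Heegaard surface formed by these two pages. Their boundaries meet the first page in $F_1(R_1)$ and $F_1(R_2)$, and the second page in $F_3(R_0)$ and $F_3(R_3)$. So the boundaries are disjoint. They cross the knot and form no bigons with it, so they are essential. The splitting is therefore weakly reducible. \qed

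\end{document}
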